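\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\dvol}{\mathrm{dvol}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Surgery and the Shi--Tam inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fill-ins, total mean curvature, Brown--York mass, surgery, positive mass theorem}

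\begin{abstract}
The Shi--Tam inequality says that a strictly convex Euclidean domain has the largest total mean curvature among all mean convex fill-ins of its boundary with non-negative scalar curvature. We determine the topological range of this inequality. A compact Euclidean domain is isotopic to one that satisfies it if and only if it is built from handles of codimension at least three. In particular, the inequality and its rigidity statement hold for thin tubes around closed submanifolds of codimension at least three. The fill-ins need not be spin and may have any topology. This gives the optimal constant in Gromov's total mean curvature problem, and positivity of the Brown--York mass, for thin rings $S^1\times S^2\subset\R^4$ and for boundaries with arbitrary fundamental group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(M,\gamma)$ be a closed Riemannian manifold of dimension $n\ge2$. By a \emph{fill-in} we mean a compact Riemannian manifold $(\Omega,g)$ without closed components, together with an isometry $\partial\Omega\cong(M,\gamma)$. Its mean curvature $H_g$ is taken with respect to the outward normal, so that $H=n$ for the unit ball in $\R^{n+1}$.

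Gromov conjectured that $\int_MH_g$ is bounded above in terms of $\gamma$ and a lower bound for $\scal_g$ \cite[p.~232]{Gromov}. For $H_g\ge0$ this is now a theorem, by work of Shi--Wang--Wei \cite{SWW}, Frenck--Hanke--Hirsch \cite{FHH}, B\"ar \cite{Baer1} and Wang--Wei \cite{WW}. It fails without a lower bound for $H_g$ \cite{Baer2,WangZ}. Thus
\[
\Lambda(M,\gamma):=\sup\Big\{\int_MH_g\ \Big|\ (\Omega,g)\text{ a fill-in with }\scal_g\ge0,\ H_g\ge0\Big\}<\infty .
\]
The next problem is to find the value of $\Lambda$ and the fill-ins that attain it. This value is the reference term of the quasi-local mass $\Lambda-\int_MH$ of \cite{MM,FHH}, which was proposed in \cite{FHH} in order to treat non-spherical surfaces such as those around black rings. For a Euclidean hypersurface, the natural candidate for a maximizer is the enclosed region.

\begin{definition}
A \emph{domain} is a compact connected smooth submanifold $D\subset\R^{n+1}$ of dimension $n+1$. Let $H_0$ be the mean curvature of $M=\partial D$. We call $D$ a \emph{Shi--Tam domain} if $H_0>0$ and
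\begin{equation}\label{eq:ST}
\int_MH_g\le\int_MH_0
\end{equation}
for every fill-in $(\Omega,g)$ of $M$ with $\scal_g\ge0$ and $H_g>0$. It is \emph{rigid} if equality implies that $(\Omega,g)$ is isometric to $D$.
\end{definition}

Our main result classifies Shi--Tam domains up to isotopy.

\begin{maintheorem}
Let $n\ge2$.
\begin{enumerate}[label=\textup{\textbf{(\Alph*)}},ref=\Alph*]
\item\label{thm:A} A domain in $\R^{n+1}$ is isotopic to a Shi--Tam domain if and only if it has a handle decomposition in which all handles have codimension at least $3$. In that case it is isotopic to a rigid Shi--Tam domain whose boundary has positive scalar curvature.
\item\label{thm:B} Let $K\subset\R^{n+1}$ be a closed connected submanifold and let $r>0$ be sufficiently small. If $K$ has codimension at least $3$, then its closed $r$-neighborhood is a rigid Shi--Tam domain. Otherwise it is not a Shi--Tam domain.
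\item\label{thm:C} Let $n\ge3$ and let $D$ be any domain whose boundary $M$ has positive mean curvature and positive scalar curvature. There is a constant $C(D)$ such that every fill-in of $M$ with $\scal_g\ge0$ and $H_g>0$ satisfies
\[
\int_M(H_g-H_0)\le C(D)\Big(\int_M(H_0-H_g)_+\Big)^2 .
\]
\end{enumerate}
\end{maintheorem}

The boundaries in Theorem~\ref{thm:A} include $S^p\times S^q$ for all $p\ge1$, $q\ge2$, and connected sums of such products. For each $n\ge4$ they realize all finitely presented fundamental groups.

Shi and Tam proved that strictly convex domains are rigid Shi--Tam domains \cite{ST}. Eichmair, Miao and Wang asked how far convexity can be relaxed \cite{EMW}. They treated hypersurfaces that can be expanded to convex ones through hypersurfaces of positive mean and scalar curvature. These include the star-shaped hypersurfaces with this curvature condition, and they are all spheres. For arbitrary domains, Hijazi and Montiel proved $\int H_g\le\int H_0^2/H_g$ for spin fill-ins inducing the Euclidean spin structure \cite{HM}; see also \cite{Baer1,Chow}. Theorem~\ref{thm:C} can be viewed as an $L^1$ counterpart of their inequality which needs no spin structure. Bounds for boundaries that are tori or have a torus factor were obtained in \cite{CLSZ,AHK,WangY}, mostly under topological assumptions on the fill-in.

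Fill-ins of a different topology are real competitors. York's computation \cite{York} shows that the flat fill-in $S^1\times B^3$ of the product $S^1\times S^2$ has smaller total mean curvature than a Riemannian Schwarzschild metric on $D^2\times S^2$ when the length of the circle is less than $32\pi/27$ times the radius of the sphere. By Theorem~\ref{thm:B}, no change of topology can improve on a thin ring in $\R^4$.

\begin{convention}
We write $x_\pm=\max\{\pm x,0\}$ and usually omit volume forms. A handle $D^p\times D^{q}$, $p+q=n+1$, has index $p$ and codimension $q$. In Sections~\ref{sec:collars}--\ref{sec:ancient} we assume $n\ge3$.
\end{convention}

\subsection{Proof outline}
The proofs in \cite{ST,EMW} extend a fill-in by a scalar flat metric along a foliation of $\R^{n+1}\setminus D$. The excess $\int(H-H_0)$ increases along the leaves, and its limit is non-positive by the positive mass theorem. Such a foliation is not available when $\partial D$ is not a sphere.

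We stop the extension at a fixed leaf, of the same topology as $\partial D$. By Theorem~\ref{thm:C}, the excess there is at most quadratic in $\int(H_0-H)_+$. The latter quantity decreases along the foliation, while the excess grows at a rate bounded below by its square. If the foliation is long enough, the accumulated growth exceeds the final excess, so the initial excess was non-positive.

The main difficulty in Theorem~\ref{thm:C} is that $H$ evolves by a very fast diffusion equation, which does not regularize $L^1$ data. We have to use that $H$ comes from a fill-in. In Section~\ref{sec:local} we deduce from the known cases of Gromov's conjecture that $\int_{B_r}H\le Cr^{n-1}$. In Section~\ref{sec:quadratic} this bound yields an $L^\infty$ estimate by De Giorgi iteration, and a conformal change finishes the proof.

\subsection{Surgery for ancient flows}
The long foliations we need are ancient supersolutions of the inverse curvature flow used in \cite{EMW}. In Section~\ref{sec:ancient} we show that their existence is preserved by attaching handles of codimension at least $3$. This is a parametric version of the constructions of Gromov--Lawson \cite{GL} and Lawson--Michelsohn \cite{LM}, and the main part of our bending profile is modeled on that of \cite{FHH}. Section~\ref{sec:obstruction} shows that the condition on the codimension is necessary, and Section~\ref{sec:mass} gives the consequence for quasi-local mass.

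\begin{remark}
For $n\le6$ we only need the classical positive mass theorems. For $n\ge7$ we rely on their recent extensions to all dimensions \cite{BW,HKLZ}. Our method does not decide whether every domain as in Theorem~\ref{thm:C} is a Shi--Tam domain.
\end{remark}

\section{Quasi-spherical collars}\label{sec:collars}

It is convenient to allow metrics with \emph{corners}. These are obtained by gluing finitely many smooth pieces along isometric boundary components, in such a way that the two outward mean curvatures have non-negative sum. Scalar curvature bounds refer to the smooth pieces.

\begin{definition}
A smooth function $h>0$ on $(M,\gamma)$ is \emph{$\sigma$-admissible} if there is a fill-in, possibly with corners, with $\scal\ge\sigma$ and $H\ge h$. We call it \emph{admissible} if it is $0$-admissible.
\end{definition}

We use the following two results.

\begin{theorem}\label{thm:inputs}\leavevmode
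\begin{enumerate}[label=\textup{(\roman*)}]
\item A complete asymptotically flat manifold, possibly with corners, with $\scal\ge0$ has non-negative mass.
\item Let $\gamma$ be a metric on a finite disjoint union of $n$-spheres and let $\sigma\in\R$. Then $\int h$ is bounded above, uniformly over all $\sigma$-admissible $h$.
\end{enumerate}
\end{theorem}

Part (i) is the positive mass theorem \cite{SY,BW} combined with Miao's treatment of corners \cite{Miao}. Part (ii) follows from \cite[Theorem~B and Remark~1.2]{FHH}, which builds on \cite{SWW}, and from \cite{HKLZ} if $n\ge7$. Here the corners are first smoothed, at the cost of an arbitrarily small decrease of $\sigma$ \cite[Theorem~4.11]{BH}.

Next we recall Bartnik's construction \cite{Bartnik}; compare \cite[Section~2]{EMW} and \cite{SWW,WW}.

\begin{lemma}\label{lem:collar}
Let $\gamma_t$, $t\in[t_0,t_1]$, be a smooth path of metrics on $M$ with scalar curvatures $R_t>\sigma$. Put $P=\frac12\tr\dot\gamma_t$ and $Q=\frac14|\dot\gamma_t|^2$, and assume $P>0$. Let $h$ be $\sigma$-admissible for $\gamma_{t_0}$. Then there is a smooth function $U>0$ on $M\times[t_0,t_1]$ such that $H=P/U$ equals $h$ at $t_0$, is $\sigma$-admissible for $\gamma_t$ at each time $t$, and satisfies
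\begin{equation}\label{eq:evolution}
\partial_t(H\,\dvol)=\Big(-\Delta U+\frac{R_t-\sigma}2\,U+\frac{P^2-Q}{2U}\Big)\dvol .
\end{equation}
Moreover $U\le C(t-t_0)^{-1/2}$, where $C$ depends only on positive lower bounds for $P$ and $R_t-\sigma$ and on upper bounds for $n$, $t_1-t_0$, $|\dot\gamma_t|$ and $|\ddot\gamma_t|$.
\end{lemma}

\begin{proof}
The slices of $U^2dt^2+\gamma_t$ have mean curvature $P/U$. By the Gauss equation and the variation formula for mean curvature, this metric has scalar curvature $\sigma$ if and only if \eqref{eq:evolution} holds. Equivalently,
\[
P\,\partial_tU=U^2\Delta U-\tfrac12(R_t-\sigma)U^3+\big(\partial_tP+\tfrac12(P^2+Q)\big)U .
\]
Comparison with an ODE $y'=-cy^3+Cy$ gives the stated upper bound. The maximum principle also gives a positive lower bound, depending on $h$. Hence the solution exists on $[t_0,t_1]$. Attaching the collar to a fill-in shows that $H$ is $\sigma$-admissible.
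\end{proof}

If $\dot\gamma_t>0$, then $P^2>Q$, and \eqref{eq:evolution} shows that $\int H$ increases.

\begin{definition}
A \emph{positive flow} is a smooth family of domains $D_t$ whose boundaries $M_t$ have mean curvature $H_0>0$, scalar curvature $R>0$ and outward normal speed $N>0$.
\end{definition}

We identify the $M_t$ along normal trajectories, so that the Euclidean metric is $N^2dt^2+\gamma_t$. Apply Lemma~\ref{lem:collar} with $\sigma=0$ to an admissible function on the initial hypersurface, and put
\begin{equation}\label{eq:notation}
u=\frac UN,\qquad w=H-H_0=H_0\,\frac{1-u}u,\qquad m(t)=\int_{M_t}w .
\end{equation}
The first formula below is the monotonicity formula of \cite{ST,EMW}.

\begin{lemma}\label{lem:monotone}
We have $m'=\frac12\int NR\,(1-u)^2/u$. The function $t\mapsto\int_{M_t}w_-$ is non-increasing, and for almost every $t$,
\[
\frac d{dt}\int_{M_t}w_+\le\int_{M_t}\frac{NR}{2H_0}\,w_+ .
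\]
\end{lemma}

\begin{proof}
The Gauss equation gives $P^2-Q=N^2R$, and $U=N$ also solves \eqref{eq:evolution}. Subtracting the two equations, we find
\[
\partial_t(w\,\dvol)=\Big(\Delta z+\frac{NR}2\,\frac{(1-u)^2}u\Big)\dvol,\qquad z:=N(1-u).
\]
Integration over $M_t$ gives the first claim. The functions $w$ and $z$ have the same sign, and Kato's inequality gives $\int_{\{z>0\}}\Delta z\le0\le\int_{\{z<0\}}\Delta z$. The other claims follow by integrating over these two sets, since $(1-u)^2/u\le w/H_0$ where $u<1$.
\end{proof}

\section{Total mean curvature on small balls}\label{sec:local}

To localize Theorem~\ref{thm:inputs}(ii), we enlarge the fill-in by a dome over a given ball. The ball then lies in a new spherical boundary component.

\begin{proposition}\label{prop:morrey}
Let $\gamma$ range over a $C^\infty$-compact set of metrics on $M$. There is a constant $C$ such that
\[
\int_{B_r(x)}h\le Cr^{n-1}
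\]
for every ball $B_r(x)\subset(M,\gamma)$ and every admissible $h$.
\end{proposition}

\begin{proof}
By a covering argument it suffices to treat small $r$. We rescale by $r^{-1}$ and have to bound $\int_{B_1(x)}h$. The rescaled metric, again called $\gamma$, has small curvature. It is $C^2$-close to the Euclidean metric $\delta$ in normal coordinates $y$ on $B_{11}(x)$. Below, $C$ and $\kappa$ are independent of $\gamma$, $x$, $r$ and $h$.

\smallskip\noindent\emph{Step 1: a lower bound for the mean curvature.}
Using a fixed cutoff function, let $\gamma'$ interpolate between $4\delta$ on $\{|y|\le9\}$ and $4\gamma$ outside $\{|y|\le10\}$. The path $\gamma_t=(1-t)\gamma+t\gamma'$ satisfies $\dot\gamma_t\ge2\gamma$ and $R_t\ge-1$. Lemma~\ref{lem:collar} with $\sigma=-2$ gives $U\le Ct^{-1/2}$. Hence the mean curvature $h_1$ at $t=1$ is at least some $\kappa>0$. Let $\chi$ be a cutoff function equal to $1$ on $\{|y|\le1\}$ and supported in $\{|y|<2\}$. By \eqref{eq:evolution},
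\[
\frac d{dt}\int\chi H\ge-\int U\Delta\chi\ge-Ct^{-1/2}.
\]
It therefore suffices to bound $\int_{\{|y|\le2\}}h_1$. We decrease $h_1$ outside $\{|y|\le2\}$, keeping $h_1\ge\kappa$, so that $h_1=\kappa$ outside $\{|y|\le3\}$. Let $\Omega$ be a fill-in of $(M,\gamma')$, with corners, which has $\scal\ge-2$ and $H\ge h_1$.

\smallskip\noindent\emph{Step 2: the model dome.}
On $\R^n\times\R$, with coordinates $(y,s)$, consider the metric $g_\kappa=ds^2+4e^{2\kappa s/n}\delta$. Its horizontal hyperplanes have mean curvature $\kappa$. Let
\[
W=\{s\le0\}\cup\{5\le|(y,s)|\le6\},
\]
with the two edges rounded off by adding material inside $\{4<|(y,s)|<7\}$. One component $S$ of $\partial W$ is a sphere containing the disc $\{|y|\le4,\ s=0\}$. Let $g_S$ be its induced metric.

The mean curvature of $\partial W$ equals $\kappa$ on $\{s=0\}$, so it is positive outside a compact subset of $\{s>0\}$. Choose a smooth function $\psi$ with compact support in $\{s>0\}$ which vanishes on $\partial W$ and whose outward normal derivative is non-negative, and large on that compact subset. Then $\partial W$ has positive mean curvature for $e^{2\psi}g_\kappa$. These choices depend only on $n$ and $\kappa$.

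\smallskip\noindent\emph{Step 3: attaching the dome.}
Let $\zeta\ge0$ be equal to $1$ on $\{|y|\le3\}$ and supported in $\{|y|<4\}$. Attach to $\Omega$ the slab $M\times[0,\tau]$ with the metric
\[
ds^2+\exp\big(\tfrac2n(h_1s-L\zeta s^2)\big)\,\gamma' .
\]
The slice $s=0$ has mean curvature $h_1$, so this gluing produces a corner. Along that slice the scalar curvature is $\scal_{\gamma'}+4L\zeta-\frac{n+1}nh_1^2$. We first take $L$ large and then $\tau$ small, both depending on $h_1$, and obtain $\scal\ge-2-2\kappa^2$ on the slab.

Over $\{4\le|y|\le9\}$ the metric of the slab is $g_\kappa$. So we can place $W\cap\{s\ge0\}$ on top of the slab, translated by $\tau$ in the $s$-direction and equipped with the metric $e^{2\psi(y,s-\tau)}g_\kappa$. For small $\tau$ the resulting manifold has $\scal\ge-C$ and positive mean curvature, and $S$ is one of its boundary components. As $\tau\to0$, the metric on $S$ converges smoothly to $g_S$, and the mean curvature on $\{|y|\le2\}$ converges to $h_1$.

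Attach to $S$ a collar from Lemma~\ref{lem:collar}, along the linear path from its metric to $2g_S$. We may use a value of $\sigma$ depending only on $g_S$, and the total mean curvature increases. Finally, double the manifold along all other boundary components. The result is a fill-in, with corners, of two copies of $(S,2g_S)$, with $\scal\ge-C$ and $H>0$. Theorem~\ref{thm:inputs}(ii) and the limit $\tau\to0$ give $\int_{\{|y|\le2\}}h_1\le C$.
\end{proof}

\section{The quadratic inequality}\label{sec:quadratic}

We begin with a version of Theorem~\ref{thm:C} for data that are uniformly close to the Euclidean ones. Note that a domain with $H_0>0$ has connected boundary and connected complement.

\begin{lemma}\label{lem:conformal}
Let $D$ be a domain with $H_0>0$. There are $\eps_1,C>0$ such that if $H_0+w$ is admissible on $M=\partial D$ and $|w|\le\eps_1$, then $\int_Mw\le C\int_Mw^2$.
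\end{lemma}

\begin{proof}
Let $E$ be the closure of $\R^{n+1}\setminus D$. Glue it to a fill-in $\Omega$ with $\scal\ge0$ and $H\ge H_0+w$, and call the result $(X,g)$. Let $\dot H^1(X)$ be the completion of $C_c^\infty(X)$ in the Dirichlet norm. The trace inequality gives a constant $c_E$, depending only on $E$, with $\int_Mv^2\le c_E\int_E|\nabla v|^2$ for $v\in\dot H^1(X)$. Put $a_n=\frac{2n}{n-1}$ and $\eps_1=a_n/(2c_E)$. Then
\[
\mathcal Q(v)=a_n\int_X|\nabla v|^2+\int_Mw\,(1+v)^2
\]
is strictly convex and coercive on $\dot H^1(X)$. Let $v$ be its minimizer and put $\varphi=1+v$. This function is harmonic away from $M$ and smooth on each piece of $X$. If $\nu$ is the normal of $M$ pointing into $E$, then
\[
a_n\big(\partial_\nu\varphi|_\Omega-\partial_\nu\varphi|_E\big)+w\varphi=0 .
\]
Since $|\varphi|-1$ is also a minimizer, we have $\varphi\ge0$. The maximum principle and Hopf's lemma give $\varphi>0$.

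The metric $\varphi^{4/(n-1)}g$ has $\scal\ge0$. Mean curvatures transform by the rule $H\mapsto\varphi^{-\frac{n+1}{n-1}}(H\varphi+a_n\partial_\nu\varphi)$. Hence the corner inequality holds along $M$, and it is preserved at the corners of $\Omega$. At infinity $\varphi=1+A|x|^{1-n}+O(|x|^{-n})$, and Theorem~\ref{thm:inputs}(i) gives $A\ge0$. Integration by parts shows that $\mathcal Q(v)=-a_n(n-1)\mathrm{vol}(S^n)A\le0$. On the other hand,
\[
\mathcal Q(v)\ge\int_M\Big(w+2wv+\frac{a_n}{2c_E}v^2\Big)\ge\int_Mw-\frac{2c_E}{a_n}\int_Mw^2 .\qedhere
\]
\end{proof}

Now let $D$ be as in Theorem~\ref{thm:C}. Choose $\tau>0$ such that the outer parallel hypersurfaces $M_t$, $t\in[0,2\tau]$, form a positive flow. Here $N=1$. Given an admissible $h$ on $M_0$, we use the notation \eqref{eq:notation}. Constants in the rest of this section depend only on $D$ and $\tau$.

\begin{lemma}\label{lem:smoothing}
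There are $\eps_0,C>0$ such that if $\eps:=\int_M|h-H_0|\le\eps_0$, then $|w|\le C\eps$ on $M_{2\tau}$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:monotone} gives
\begin{equation}\label{eq:L1}
\int_{M_t}|w|\le C\eps\qquad\text{for }t\in[0,2\tau].
\end{equation}
Since $\partial_t(H_0\dvol)=R\,\dvol$, equation \eqref{eq:evolution} reads
\begin{equation}\label{eq:u}
H_0\,\partial_t(u^{-1})=-\Delta u+\tfrac12R\,(u-u^{-1}).
\end{equation}
By Lemma~\ref{lem:collar} we have $u\le C$ for $t\ge\tau$. We claim that also $u\ge\frac14$ for $t\ge\tau$, provided $\eps_0$ is small.

The function $H_0/u$ is admissible at each time. By Proposition~\ref{prop:morrey}, the measures $\mu_t=u^{-1}\dvol$ satisfy $\mu_t(B_r)\le Cr^{n-1}$. For such measures the trace inequality of Adams \cite{Adams}, \cite[Section~1.4]{Mazya} states that
\begin{equation}\label{eq:adams}
\Big(\int|f|^{2/\theta}d\mu_t\Big)^{\theta}\le C\|f\|_{H^1(M_t)}^2,\qquad\theta=\frac{n-2}{n-1}.
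\end{equation}

For $k\in[\frac14,\frac12]$ put $f_k=(k-u)_+$. Define $\Psi_k=k/u-1-\log(k/u)$ on $\{u<k\}$ and $\Psi_k=0$ elsewhere. Then $0\le\Psi_k\le u^{-1}$ and $\partial_t\Psi_k=f_k\,\partial_t(u^{-1})$. We multiply \eqref{eq:u} by $f_k$ and integrate. The last term of \eqref{eq:u} is negative on $\{u<k\}$, so
\begin{equation}\label{eq:energy}
\frac d{dt}\int H_0\Psi_k+\int|\nabla f_k|^2\le\int R\,\Psi_k\le C\mu_t\{u<k\}.
\end{equation}
For $j\ge0$ set
\[
k_j=\tfrac14+2^{-j-2},\quad t_j=(1-2^{-j})\tau,\quad y_j(t)=\mu_t\{u<k_j\},\quad Y_j=\int_{t_j}^{2\tau}y_j\,dt .
\]
Multiply \eqref{eq:energy} by a function of $t$ that increases linearly from $0$ to $1$ on $[t_j,t_{j+1}]$ and equals $1$ afterwards. Using also $\int f_{k_j}^2\le y_j$, we get
\[
\sup_{t\ge t_{j+1}}\int\Psi_{k_j}+\int_{t_{j+1}}^{2\tau}\|f_{k_j}\|_{H^1}^2\,dt\le C2^jY_j .
\]
On $\{u<k_{j+1}\}$ we have $f_{k_j}\ge2^{-j-3}$. On this set we also have $\Psi_{k_j}\ge C^{-1}4^{-j}u^{-1}$, because $(x-1-\log x)/x$ is increasing for $x\ge1$ and vanishes to second order at $x=1$. Together with \eqref{eq:adams}, these bounds give
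\[
\sup_{t\ge t_{j+1}}y_{j+1}\le C8^jY_j\qquad\text{and}\qquad\int_{t_{j+1}}^{2\tau}y_{j+1}^\theta\,dt\le C8^jY_j .
\]
Consequently $Y_{j+1}\le C8^jY_j^{2-\theta}$, where $2-\theta>1$. Since $u^{-1}\le2w/H_0$ on $\{u<\frac12\}$, the bound \eqref{eq:L1} gives $Y_0\le C\eps$. For small $\eps_0$ the recursion implies $Y_j\to0$, which proves the claim.

By \eqref{eq:u}, the function $z=1-u$ satisfies
\[
\partial_tz=\frac{u^2}{H_0}\Delta z-\frac{R\,u(1+u)}{2H_0}\,z .
\]
On $[\tau,2\tau]$ this is a uniformly parabolic linear equation with bounded coefficients. The local maximum principle of Krylov--Safonov \cite[Chapter~VII]{Lieberman} bounds $\sup_{M_{2\tau}}|z|$ by $C\int_\tau^{2\tau}\!\int|z|$. Since $|z|$ and $|w|$ are comparable on this interval, the lemma follows from \eqref{eq:L1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We prove the inequality for every admissible $h$ in place of $H_g$. Write $w=h-H_0$, $\eps=\int_M|w|$ and $\eta=\int_Mw_-$. After decreasing $\eps_0$, Lemmas~\ref{lem:monotone}, \ref{lem:conformal} and~\ref{lem:smoothing} give a constant $C_1$ with $C_1\eps_0\le\frac14$ such that
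\begin{equation}\label{eq:small}
\eps-2\eta=m(0)\le m(2\tau)\le C_1\eps^2\qquad\text{whenever }\eps\le\eps_0 .
\end{equation}
Thus $\eps\le\eps_0$ implies $\eps\le\frac83\eta$, and hence $\int_Mw\le8C_1\eta^2$.

Now let $\eps>\eps_0$. We claim that $\eta\ge\eps_0/4$. Suppose not, and choose a smooth function $\beta$ with $0\le\beta\le w_+$ and $\int(w_+-\beta)<\eps_0/2$. The functions $h-s\beta$, $s\in[0,1]$, are admissible and have the same value of $\eta$. By continuity, one of them has $L^1$-distance exactly $\eps_0$ from $H_0$. For this function \eqref{eq:small} gives $\eps_0\le\frac83\eta$, a contradiction. So $\eta\ge\eps_0/4$, and Proposition~\ref{prop:morrey} yields $\int_Mw\le C\le16C\eps_0^{-2}\eta^2$.
\end{proof}

\section{Ancient flows and handle attachments}\label{sec:ancient}

\begin{definition}
An \emph{ancient flow} is a positive flow $(D_t)_{t\in(-\infty,0]}$ with $N\ge cH_0/R$ for some constant $c>0$.
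\end{definition}

The round balls of radius $e^t$ are an example.

\begin{proposition}\label{prop:criterion}
If $(D_t)$ is an ancient flow, then $D_{-T}$ is a rigid Shi--Tam domain for all large $T$. Moreover, $\int h\le\int H_0$ for every admissible $h$ on $\partial D_{-T}$.
\end{proposition}

\begin{proof}
Let $h$ be admissible on $M_{-T}$. We use the notation \eqref{eq:notation} on $[-T,0]$. Put $\eta=\int_{M_0}w_-$ and $I=\int_{M_0}H_0$. Since $\frac d{dt}\int H_0=\int NR>0$, we have $\int_{M_t}H_0\le I$. Lemma~\ref{lem:monotone} and the Cauchy--Schwarz inequality give, for each $t$,
\[
\eta^2\le\Big(\int_{M_t}w_-\Big)^2\le\int_{\{u>1\}}NR\,\frac{(1-u)^2}u\cdot\int_{\{u>1\}}\frac{H_0^2}{NR\,u}\le\frac{2I}c\,m'(t).
\]
Hence $G:=m(0)-m(-T)\ge cT\eta^2/(2I)$. Theorem~\ref{thm:C}, in the form proved above, gives $m(0)\le C(D_0)\eta^2$. For $T\ge4IC(D_0)/c$ we conclude that $m(0)\le G/2$, that is,
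\[
\int_{M_{-T}}(h-H_0)=m(-T)\le-\frac G2\le0 .
\]

Suppose that equality holds in \eqref{eq:ST} for a smooth fill-in $(\Omega,g)$. Then $G=0$, so $u\equiv1$ and $H_g=H_0$. We finish as in \cite[Section~4]{EMW}. The metric $g$ maximizes total mean curvature. It is scalar flat, since otherwise the conformal change to a scalar flat metric with the same boundary metric would increase $H_g$. It is then Ricci flat by \cite[Corollary~2.1]{MST}. Finally, a fill-in of a Euclidean hypersurface with $\mathrm{Ric}\ge0$ and $H_g\ge|H_0|$ is isometric to the enclosed domain \cite[Proposition~1]{HW}.
\end{proof}

\begin{proposition}\label{prop:surgery}
Let $(D_t)$ be an ancient flow. Let the domain $D'$ be obtained from $D_0$ by attaching a handle of index $p\ge1$ and codimension $q\ge3$ inside $\R^{n+1}$. Then there is an ancient flow whose domains are isotopic to $D'$.
\end{proposition}

\begin{proof}
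For symmetric bilinear forms $B$ on an $n$-dimensional Euclidean space, put
\[
\Gamma=\{\tr B>|B|\},\qquad S(B)=\tr B-\frac{|B|^2}{\tr B}.
\]
The set $\Gamma$ is an open convex cone. On it, $S$ is positive, concave and homogeneous of degree one, so $S(B+B')\ge S(B)+S(B')$. A hypersurface has $H_0>0$ and $R>0$ if and only if its second fundamental form $A_0$ lies in $\Gamma$, and then $R/H_0=S(A_0)$.

\smallskip\noindent\emph{Step 1: the new domains.}
Let $O=\R^{n+1}\setminus\bigcap_tD_t$. Let $\rho\colon O\to\R$ be a smooth function which equals $t$ on $M_t$ and is positive outside $D_0$. Since $N=1/|\nabla\rho|$, our assumption says that
\begin{equation}\label{eq:rho}
\nabla^2\rho|_{\nabla\rho^\perp}\in\Gamma,\qquad S\big(\nabla^2\rho|_{\nabla\rho^\perp}\big)\ge c|\nabla\rho|^2\qquad\text{on }\{\rho\le0\}.
\end{equation}
After an isotopy, $\nabla\rho$ is tangent to the core disc of the handle near its boundary. We extend the core by following the gradient lines of $\rho$ backwards from its boundary. This gives a properly embedded submanifold $Z\subset O$ of codimension $q$, to which $\nabla\rho$ is tangent on $\{\rho\le0\}$. Let $r$ denote the distance from $Z$.

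Fix a smooth non-increasing function $\chi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $\eps>0$ define
\[
a_\eps(r)=\chi(r/\eps)\big(\eps^2r^{-1/4}+\eps^{11}r^{-1}\big),\qquad\varphi_\eps(r)=\int_r^\infty a_\eps(s)\,ds .
\]
The function $\varphi_\eps$ vanishes for $r\ge2\eps$, tends to $\infty$ as $r\to0$, and is non-decreasing in $\eps$. For $t\le-1$ put
\[
F=\rho-\varphi_\eps(r),\qquad D_{t,\eps}=D_t\cup Z\cup\{F\le t\}.
\]
We claim that for every compact interval $J\subset(-\infty,-1]$ and all sufficiently small $\eps$, the function $F$ is smooth near $F^{-1}(J)$ and satisfies
\begin{equation}\label{eq:F}
\nabla F\ne0,\qquad\nabla^2F|_{\nabla F^\perp}\in\Gamma,\qquad S\big(\nabla^2F|_{\nabla F^\perp}\big)\ge\frac c2|\nabla F|^2\qquad\text{on }F^{-1}(J).
\end{equation}

\smallskip\noindent\emph{Step 2: proof of \eqref{eq:F}.}
All error terms are uniform on $F^{-1}(J)$, and $o(1)$ refers to $\eps\to0$. Since $\rho\ge\min J$ on this set, only a compact part of $Z$ is involved. So $r$ is smooth where $0<r\le2\eps$, and there $\nabla^2r=r^{-1}\Pi+O(1)$. Here $\Pi$ is the orthogonal projection onto the $(q-1)$-dimensional space of vectors that are orthogonal to $\nabla r$ and to the tangent space of $Z$ at the nearest point. With $a=a_\eps(r)$ we have
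\[
\nabla F=\nabla\rho+a\nabla r,\qquad\nabla^2F=\nabla^2\rho+a\nabla^2r+a'\,dr^2 .
\]
Where $r\ge\eps$, the quantities $\varphi_\eps$, $a$, $a/r$ and $a'$ are $O(\eps^{3/4})$. There \eqref{eq:F} follows from \eqref{eq:rho}.

Let $r\le\eps$ and put $b=\eps^2r^{-1/4}$. Then
\[
a=b+\eps^3b^4,\qquad\beta:=-\frac{ra'}a=\frac{b/4+\eps^3b^4}{b+\eps^3b^4}\in[\tfrac14,1].
\]
We first distinguish two ranges of $b$.
\begin{itemize}
\item If $b\ge\eps^{-1/2}$, then $\nabla F\ne0$ and $\nabla F/|\nabla F|=\nabla r+o(1)$.
\item If $b\le\eps^{-1/2}$, then $\beta\le\frac14+\eps^{3/2}$ and $r\ge\eps^{10}$. Hence $\varphi_\eps(r)=o(1)$ and $\rho\le-\frac12$. So $|\nabla\rho|$ is bounded away from zero, and $\nabla\rho$ is tangent to $Z$ up to $O(r)$. It follows that $|\nabla F|$ is bounded away from zero and that $\Pi\nabla F=O(r)$.
\end{itemize}
In both ranges we can write
\[
\nabla^2F|_{\nabla F^\perp}=B_0+\lambda B_1,\qquad\lambda=\frac ar,
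\]
where $B_0=\nabla^2\rho|_{\nabla F^\perp}$ is bounded and $B_1=(\Pi-\beta\,dr^2)|_{\nabla F^\perp}+O(r)$. Up to $o(1)$, the form $B_1$ has the eigenvalue $1$ with multiplicity $q-1$, one eigenvalue $-x$ with $x\in[0,\frac14]$, and zero as its remaining eigenvalues. A form $B$ with exactly these eigenvalues has positive trace, and
\[
(\tr B)^2-|B|^2=(q-1)(q-2-2x)\ge1,
\]
because $q\ge3$. Hence $B_1$ lies in a fixed compact subset of $\Gamma$.

If $a\le\eps^{1/4}$, then we are in the second range and $\nabla F=\nabla\rho+o(1)$. By \eqref{eq:rho} we get $B_0\in\Gamma$ and
\[
S(B_0+\lambda B_1)\ge S(B_0)\ge(c-o(1))|\nabla F|^2 .
\]
If $a\ge\eps^{1/4}$, then $\lambda\ge\eps^{-3/4}$. Thus $B_0+\lambda B_1=\lambda(B_1+o(1))$ lies in $\Gamma$, and $S(B_0+\lambda B_1)\ge c_1\lambda$ for a constant $c_1>0$. Moreover
\[
\frac{|\nabla F|^2}\lambda\le C\Big(\frac1\lambda+ar\Big)=C\Big(\frac1\lambda+\eps^2r^{3/4}+\eps^{11}\Big)=o(1).
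\]
This proves \eqref{eq:F}.

\smallskip\noindent\emph{Step 3: the new flow.}
Choose a smooth non-decreasing function $\eps(t)>0$ on $(-\infty,-1]$ which is small enough for \eqref{eq:F} on each interval $J=[-j-1,-j]$. Put $D'_t=D_{t,\eps(t)}$. The boundary of $D_t'$ is the zero set of $\rho-\varphi_{\eps(t)}(r)-t$, and the $t$-derivative of this function is at most $-1$. So the normal speed is at least $1/|\nabla F|$. By \eqref{eq:F}, the family $(D'_{t-1})_{t\le0}$ is an ancient flow with constant $c/2$.

The domain $D'_t$ is the union of $D_t$ and a thin tube around the disc $Z\setminus\operatorname{int}D_t$, whose boundary flares out into $M_t$. It is therefore $D_t$ with a handle attached along this disc. The flow carries the pair formed by $D_t$ and this disc to the pair formed by $D_0$ and the original core. By uniqueness of tubular neighborhoods, $D'_t$ is isotopic to $D'$.
\end{proof}

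\section{The obstruction in codimension at most two}\label{sec:obstruction}

In this section $n\ge2$. The necessary condition comes from a second variation at high frequency. The first variation of the same functional was studied in \cite{MST}.

\begin{proposition}\label{prop:newton}
Let $D$ be a Shi--Tam domain with boundary metric $\gamma$ and second fundamental form $A_0$. Then $\mathcal T:=H_0\gamma-A_0$ is positive semidefinite. Equivalently, any $n-1$ principal curvatures have non-negative sum.
\end{proposition}

\begin{proof}
Suppose not. Then there are smooth functions $\ell$ and $\psi\not\equiv0$ on $M$ with $\mathcal T(\nabla\ell,\nabla\ell)<0$ on the support of $\psi$. For large $j$ put $f=j^{-1}\psi\sin(j\ell)$.

Extend $f\nu$ to a vector field $V$ on $D$ and consider the flat metrics $\delta_t=(\mathrm{id}+tV)^*\delta$. They induce $\gamma_t=\gamma+2tfA_0+t^2(df^2+f^2A_0^2)$ on $M$. Let $s$ be the distance from $M$. In Fermi coordinates put $k_1=-2\chi(js)fA_0$, with $\chi$ as in the previous section. Then $\|k_1\|^2_{H^1(D)}=O(1/j)$. Let $k_2$ be any smooth extension of $-df^2-f^2A_0^2$ to $D$. The metrics
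\[
g_t=\delta_t+tk_1+t^2k_2
\]
induce exactly $\gamma$ on $M$.

Consider $\cA(g)=\frac12\int_D\scal_g+\int_MH_g$. Its first variation at the flat metric $\delta_t$ is $k\mapsto\int_M\pi_t\cdot k$. Here $\pi_t$ is the contravariant tensor density $\frac12(H_t\gamma_t-A_t)\dvol_{\gamma_t}$ formed from the boundary data of $\delta_t$. Taylor expansion around $\delta_t$ gives
\begin{align*}
\cA(g_t)-\cA(\delta)&=\int_0^t\!\!\int_M\pi_{t'}\cdot\dot\gamma_{t'}\,dt'-\int_M\pi_t\cdot(\gamma_t-\gamma)+\frac{t^2}2D^2\cA_\delta(k_1,k_1)+O(t^3)\\
&=\frac{t^2}2\Big(-\int_M\dot\pi_0\cdot\dot\gamma_0+D^2\cA_\delta(k_1,k_1)\Big)+O(t^3).
\end{align*}
We have $\dot\gamma_0=2fA_0$ and $\dot\pi_0=\frac12(\nabla^2f-(\Delta f)\gamma+O(|f|))\dvol_\gamma$. The Codazzi equation gives $\dv\mathcal T=0$. Therefore
\[
-\int_M\dot\pi_0\cdot\dot\gamma_0=\int_Mf\,\langle\mathcal T,\nabla^2f\rangle+O(j^{-2})=-\int_M\mathcal T(\nabla f,\nabla f)+O(j^{-2}).
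\]
For metrics of the form $ds^2+\gamma(s)$ on a collar which equal $\delta$ elsewhere, $\cA$ is a constant plus $\frac12\iint(\scal_{\gamma(s)}+H^2-|A|^2)\,\dvol\,ds$. After an integration by parts on the slices, this gives $|D^2\cA_\delta(k_1,k_1)|\le C\|k_1\|_{H^1}^2=O(1/j)$.

For small $t$ solve $2a_n\Delta_{g_t}\varphi=\scal_{g_t}\varphi$ with $\varphi=1$ on $M$, where $a_n=\frac{2n}{n-1}$. Then $\hat g_t=\varphi^{4/(n-1)}g_t$ is a scalar flat fill-in of $(M,\gamma)$ with positive mean curvature. We have $\varphi=1+t\varphi_1+O(t^2)$, where $2a_n\Delta\varphi_1=\dv(\dv k_1-d\tr k_1)$ and $\varphi_1|_M=0$. Hence $\int|\nabla\varphi_1|^2=O(1/j)$, and
\[
\int_MH_{\hat g_t}=\cA(g_t)+\frac12\int_D\scal_{g_t}(\varphi-1)=\cA(g_t)-a_nt^2\int_D|\nabla\varphi_1|^2+O(t^3).
\]
Altogether,
\[
\int_M(H_{\hat g_t}-H_0)=t^2\Big(-\frac12\int_M\mathcal T(\nabla f,\nabla f)+O(1/j)\Big)+O(t^3).
\]
As $j\to\infty$, the bracket tends to $-\frac14\int\psi^2\,\mathcal T(\nabla\ell,\nabla\ell)>0$. Fixing a large $j$ and then a small $t$ contradicts \eqref{eq:ST}.
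\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $D$ be a Shi--Tam domain. We use the standard Morse theory of partially convex boundaries; compare \cite{Sha}. For a generic unit vector $e$, the height function $\langle\cdot,e\rangle$ is a Morse function on $M$, and it has no critical points in the interior of $D$. Its sublevel sets in $D$ change only at the points of $M$ with $\nu=-e$. At each such point a handle is attached, whose index is the number of negative principal curvatures there. By Proposition~\ref{prop:newton} this number is at most $n-2$. So all handles have codimension at least $3$.

Conversely, let $D$ have such a handle decomposition. Since $D$ is connected, we may assume that there is exactly one $0$-handle. It is isotopic to a round ball. If $n=2$, there are no other handles, and \cite{ST} applies. If $n\ge3$, we start from the round ancient flow and apply Proposition~\ref{prop:surgery} to one handle after the other, carrying the remaining handles along by ambient isotopies. This produces an ancient flow of domains isotopic to $D$, and Proposition~\ref{prop:criterion} completes the proof.
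\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $q$ be the codimension of $K$. At the point of the tube given by a unit normal $\xi$, the principal curvatures are $1/r$, with multiplicity $q-1$, and $-\lambda_i/(1-r\lambda_i)$, where the $\lambda_i$ are the principal curvatures of $K$ in direction $\xi$.

Let $q\ge3$. If $n=2$, the tube is a round ball. In general $H_0=(q-1)/r+O(1)$ and $R/H_0=(q-2)/r+O(1)$. So for $n\ge3$ and small $r_0$ the tubes of radius $r_0e^t$ form an ancient flow, and Proposition~\ref{prop:criterion} applies.

If $q=1$, the boundary of the tube is disconnected, so $H_0$ is not positive. If $q=2$, choose $\xi$ such that some $\lambda_i$ is non-zero. The sums of the $n-1$ curvatures $-\lambda_i/(1-r\lambda_i)$ at $\xi$ and at $-\xi$ add up to $-2r\sum_i\lambda_i^2/(1-r^2\lambda_i^2)<0$. One of the two sums is negative, and Proposition~\ref{prop:newton} applies.
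\end{proof}

\section{Quasi-local mass}\label{sec:mass}

Let $(\Omega,g)$ be a compact region in a time-symmetric initial data set with $\scal_g\ge0$, bounded by $(M,\gamma)$ with $H_g\ge0$. Up to normalization, its mass in the sense of \cite{MM,FHH} is $\Lambda(M,\gamma)-\int_MH_g$. This mass is non-negative by definition, but it involves a supremum over all fill-ins. If $(M,\gamma)$ is a Euclidean hypersurface, one also has the Brown--York mass $\int_M(H_0-H_g)$, which is explicit but has no evident sign.

\begin{corollary}
Let $n\ge3$ and let $(M,\gamma)$ bound one of the rigid Shi--Tam domains $D$ constructed for Theorem~\ref{thm:A} or~\ref{thm:B}. Then
\[
\Lambda(M,\gamma)=\int_MH_0 .
\]
Hence the two masses agree and are non-negative. If $H_g>0$, they vanish only if $(\Omega,g)$ is isometric to $D$.
\end{corollary}

\begin{proof}
It remains to prove \eqref{eq:ST} for fill-ins with $H_g\ge0$. We may assume that the mean value $\bar H$ of $H_g$ is positive. Let $\psi$ be harmonic on $\Omega$ with $a_n\partial_\nu\psi=\bar H-H_g$. For small $s>0$ the metric $(1+s\psi)^{4/(n-1)}g$ has $\scal\ge0$ and $H>0$. After multiplication by a constant that tends to $1$ as $s\to0$, its boundary metric is strictly smaller than $\gamma$. The linear path from this boundary metric to $\gamma$ has positive scalar curvature. Lemma~\ref{lem:collar} with $\sigma=0$ therefore gives an admissible $h$ on $(M,\gamma)$ with $\int h\ge\int H_g-o(1)$. Now apply Proposition~\ref{prop:criterion} and let $s\to0$.
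\end{proof}

\end{document}
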